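# Superexponential growth of the vorticity gradient for smooth Euler flows without boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, compactly supported initial vorticity on the flat cylinder $\mathbb R\times\mathbb T$ whose Euler evolution has finite energy and satisfies $\|\nabla\omega(t)\|_{L^\infty}\ge c\exp(ct^2)$ for all $t\ge0$. To our knowledge, even exponential growth of the gradient was unknown for smooth finite-energy solutions in a flat domain without boundary.

## 1. Introduction

Consider the Euler equation
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_2,-\partial_1).\tag{1.1}$$
For smooth solutions, $\|\nabla\omega(t)\|_\infty$ grows at most double exponentially. Kiselev and Šverák [KS] attained this rate on the boundary of a disc, and Zlatoš [Z2] on the boundary of a half-plane. Without a boundary, the best infinite-time results are the following.

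* On $\mathbb T^2$, Zlatoš [Z1] obtained exponential growth of $\nabla\omega$ for $C^{1,\alpha}$ data that are not smooth, and of $\nabla^2\omega$ for smooth data.
* For smooth data on $\mathbb T^2$, and smooth compactly supported vorticity on $\mathbb R^2$, only superlinear growth of $\nabla\omega$ is known (Denisov [D1]; Jeong, Yao and Zhou [JYZ]).
* On $\mathbb R^2$, Chen and Zhang [CZ] obtained any prescribed rate $\exp(o(t))$, along a sequence of times, for finite-energy $H^\infty$ data with noncompact support. They also obtained double exponential growth for data with infinite energy, unbounded velocity and unbounded strain.

**Theorem.** *There is $\omega_0\in C_c^\infty(\mathbb R\times\mathbb T)$, odd in $x_2$, such that for every $s\in(1,\infty]$ the solution of (1.1) satisfies*
$$\|\nabla\omega(t)\|_{L^s}\ge c_s\exp(c_st^2)\qquad\text{for all }t\ge0,$$
*with $c_s>0$. The initial velocity and all its derivatives decay exponentially as $|x_1|\to\infty$.*

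Thus no single-exponential upper bound holds for smooth localized flows without boundary. The solution also lifts to $\mathbb R^2$, with initial velocity bounded together with all its derivatives. We do not reach the double exponential rate, and we do not treat $\mathbb T^2$ or finite energy on $\mathbb R^2$. The proof uses that shed vorticity escapes and that its influence decays exponentially with distance.

**The mechanism.** A vortex pair travels along the symmetry axis and carries a region $\Omega$ of fluid. At the rear stagnation point $A$, the flow presses towards the axis. We fill $\Omega$ with a small constant vorticity $\kappa$, except for a thin layer in which $\omega$ falls smoothly to zero. The region $\Omega$ has a corner at $A$. If the vorticity resolves this corner down to scale $r$, the strain there is of order $\kappa\log(1/r)$.

A second, slightly faster pair makes $\Omega$ shed fluid at a rate of about $e^{-\gamma t}$. The corner is then resolved to $r\approx e^{-\gamma t/2}$. Moreover, the returning fluid of intermediate vorticity passes behind $A$ and is swept away. The layer on the axis is therefore compressed at a rate proportional to $t$.

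There are two difficulties. The edge of the patch runs exponentially close to the stable separatrix of $A$, where log-Lipschitz estimates lose too much. We control it by a moment estimate with no logarithmic loss. Also, persistent oscillation of the vortex cores would overwhelm the shedding. We therefore construct the cores from $t=\infty$, while evolving the patch forward in time.

**Sources of ideas.** The logarithmic strain at a corner and its kernel estimates come from [BC, KS, Z1]. Denisov [D2] used external stirring to sharpen patch corners. The rear stagnation point of a dipole was used in [CJ, JYZ, CZ]. Eroding dipoles appear in [CGV]; see also [R] for axisymmetric flows built on the Sadovskii dipole. Vortex pairs were constructed from infinite time in [DPMP], and high moments were used to confine vorticity in [ISG].

**Conventions.** Parameters are chosen in the order $R,\gamma,\varepsilon,a,L,\eta,\kappa,T$. Each of $R,L,T$ is sufficiently large, and each of $\gamma,\varepsilon,\eta,\kappa$ sufficiently small, given its predecessors. A constant is *geometric* if it depends only on $R$. The constants $c,C$ and those in $\asymp$ are geometric. So are those in $\lesssim$ and $O(\cdot)$ in Sections 2 and 3.

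## 2. A steady state with a corner

By scaling we may take the circumference to be $2\pi R$. We restrict odd functions to the strip $S=\mathbb R\times(0,\pi R)$. Its Dirichlet Green function is
$$G(x,y)=\sum_{k\ge1}\frac{e^{-k|x_1-y_1|/R}}{\pi k}\sin\frac{kx_2}R\sin\frac{ky_2}R=\frac1{4\pi}\log\frac{\cosh\frac{x_1-y_1}R-\cos\frac{x_2+y_2}R}{\cosh\frac{x_1-y_1}R-\cos\frac{x_2-y_2}R}.\tag{2.1}$$
We also write $G$ for the integral operator, and split $G=G_0+G_r$ with $G_0=-\frac1{2\pi}\log|x-y|$. With $\bar y=(y_1,-y_2)$,
$$G\lesssim\log\Big(1+\frac{x_2y_2}{|x-y|^2}\Big),\quad|\nabla_xG|\lesssim\frac{y_2}{|x-y||x-\bar y|},\quad|\partial_{x_1}G|\lesssim\frac{x_2y_2}{|x-y||x-\bar y|^2}.\tag{2.2}$$
Each bound holds with an extra factor $e^{-|x_1-y_1|/2R}$. For $x_2\le1$,
$$\mathcal K(x,y):=\frac{\partial_{x_1}G}{x_2}=\frac2\pi\frac{(y_1-x_1)y_2}{|x-y|^2|x-\bar y|^2}+\text{smooth},\qquad\Big|\partial_2\frac{G\sigma}{x_2}\Big|\lesssim\|\sigma\|_\infty.\tag{2.3}$$
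For the last bound, $G/x_2$ is even in $x_2$, so the kernel is $O(x_2y_2|x-y|^{-4})$ when $|x-y|\ge4x_2$. The remaining region contributes $O(1)$ by scaling. Note that $\mathcal K$ is odd in $y_1-x_1$.

A unit point vortex at $be_2$ travels with speed $V(b)=\cot(b/R)/(4\pi R)$. Its stream function in the moving frame is $\Psi^b=G(\cdot,be_2)-V(b)x_2$. In the limit $R=\infty$, the function $\Psi^1/x_2$ is a negative multiple, smooth away from $e_2$, of
$$g=|x|^2+1-2x_2\coth(x_2/2).$$
The curve $g=0$ joins $(\pm\sqrt3,0)$ and lies in $\sqrt3\le|x|<3$. On it,
$$x\cdot\nabla g=|x|^2-1+x_2^2/\sinh^2(x_2/2)>0.$$
The area of $\{\Psi^b>0\}$ is proportional to $b^2$. Fix $R$ so large that this nondegenerate, star-shaped picture persists and
$$\frac d{db}\big|\{\Psi^b>0\}\big|>0\quad\text{at }b=1.\tag{2.4}$$
We have $\Psi^1\le-cx_2$ for $|x|\ge3$, because $G$ is smaller than the half-plane Green function. Put $D=\{|x-e_2|<1/2\}$.

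Fix a smooth radial $\bar\zeta\ge0$ of integral one, supported in the closed unit disc and equal to a positive constant on $|X|\le1/2$. Let $\bar\psi$ be radial with $-\Delta\bar\psi=\bar\zeta$ and $\bar\psi(0)=0$. Then $\bar\psi'<0$ away from $0$, and $\bar\zeta=F(\bar\psi)$ for a smooth $F\ge0$.

The positive function $-\bar\psi'$ solves the first angular mode of
$$-\Delta\varphi=F'(\bar\psi)\varphi.\tag{2.5}$$
Hence a regular decaying solution $\varphi_k(\varrho)$ of the $k$-th mode satisfies
$$\int_0^\infty\big(\bar\psi'^2|(\varphi_k/\bar\psi')'|^2+(k^2-1)\varrho^{-2}|\varphi_k|^2\big)\varrho\,d\varrho=0.$$
It therefore vanishes if $|k|\ge2$.

**Lemma 2.1.** *Let $b\in[1/2,1]$. Let $0\le\sigma\le1$ be even in $x_1$ and supported in $|x|\le3$. There are a speed $V$ and a function $\zeta\ge0$, even in $x_1$ and supported in $|x-be_2|<\frac54\varepsilon$, such that $\Psi=G(\zeta+\kappa\sigma)-Vx_2$ satisfies*
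$$\zeta=\varepsilon^{-2}F(\Psi-\Psi(be_2))\quad\text{on }|x-be_2|\le2\varepsilon.$$
*They depend continuously on $\kappa G\sigma\in C^1$. For $\kappa=0$ and $\varepsilon\to0$, we have $V\to V(b)$ and $\varepsilon^2\zeta(be_2+\varepsilon\,\cdot)\to\bar\zeta$ smoothly.*

*Proof.* Let $\Pi$ subtract the first-order Taylor polynomial at $0$. Put $\zeta(be_2+\varepsilon X)=\varepsilon^{-2}F(\psi(X))$. Among functions in $C^1(|X|\le2)$ that are even in $X_1$, we solve
$$\psi=\Pi G_0F(\psi)+\Pi\big[(G_r\zeta+\kappa G\sigma)(be_2+\varepsilon\,\cdot)\big].$$
The last term and its derivative in $\psi$ are $O(\varepsilon^2+\kappa\varepsilon)$.

The operator $I-\Pi G_0F'(\bar\psi)$ is Fredholm of index zero. An element of its kernel solves (2.5), so its modes $|k|\ge2$ vanish. Its modes $|k|\le1$ are harmonic near $0$ and have zero first-order Taylor polynomial, so they vanish too. The implicit function theorem gives $\psi=\bar\psi+O(\varepsilon^2+\kappa\varepsilon)$. Set $V=\partial_2G(\zeta+\kappa\sigma)(be_2)=V(b)+O(\varepsilon+\kappa)$. Elliptic regularity gives the smooth convergence. ∎

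We identify points of the axis with their first coordinate. Put $\lambda(\rho)=1+\kappa\log(1/\rho)$. For a point with polar angle $\vartheta\in(0,\pi)$, put
$$\xi=\log\tan(\vartheta/2),\qquad d=\sin\vartheta=1/\cosh\xi.$$

**Proposition 2.2.** *For $b=1$ there is a set $\Omega\supset\bar D$ such that Lemma 2.1 with $\sigma=1_\Omega$ gives a stream function $\Psi_*$ with $\Omega=\{\Psi_*>0\}$. Its boundary consists of a segment $[A,B]$ of the axis, with $B=-A$ close to $\sqrt3$, and a Lipschitz polar graph $\Gamma$ with vertical tangents at its ends.*

*Let $U=\nabla^\perp\Psi_*$ and $\rho=\min(1,|x-A|,|x-B|)$. For a geometric $c_0>0$:*

1. *If $|x_1|\le4$ and $x_2\le c_0$, then $U_1=\Lambda(x)(B^2-x_1^2)+O(x_2)$ with $\Lambda\asymp\lambda(\rho)$, and $|U_2|\lesssim\lambda(\rho)x_2$. If also $x_1\le-1$, then $-U_2\asymp\lambda(\rho)x_2$.*
2. *If $x_1\le-3$, then $U_2\le0$. If also $x_2\le c_0$ or $x_1\le-1/c_0$, then $U_1\le-c$.*
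3. *Let $\hat x$ be the radial projection of $x$ onto $\Gamma$. In the collar $\mathcal C=\{|x-\hat x|\le c_0d\}$ we have $|U|\lesssim\lambda(d)d$ and $U\cdot\nabla\xi=-\partial_{|x|}\Psi_*/(|x|d)\asymp\lambda(d)$.*

*Proof.* Consider those $\sigma$ in Lemma 2.1 that are nonincreasing in $|x_1|$. They form a convex weak-$*$ compact set. The corresponding $\Psi$ is positive on $\bar D$ and negative for $|x|\ge3$. In between it is strictly decreasing in $|x_1|$: this holds for $G\zeta$ by closeness to the point vortex, and $G\sigma$ is nonincreasing in $|x_1|$. In particular $\{\Psi=0\}$ is null. So $\sigma\mapsto1_{\{\Psi>0\}}$ is a continuous self-map, and it has a fixed point.

Away from the core and the two stagnation points, $\Psi_*$ is $C^1$-close to $\Psi^1$. Together with (2.3) and the fact that $1_\Omega$ is locally constant near the axis there, this gives the claims in that region. By symmetry it remains to consider a small fixed neighbourhood of $A$.

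There $\Phi=\Psi_*/x_2$ satisfies $\partial_1\Phi\ge\partial_1G\zeta/x_2\ge c$, and $|\partial_2\Phi|\lesssim\kappa+x_2$ by (2.3). So $\Gamma$ is a graph $x_1=X(x_2)$ of small slope. Seen from $A$, the set $\Omega$ contains the sector of angles $(0,\pi/3)$ and lies in the sector $(0,2\pi/3)$.

By (2.3), the region $|y-A|>2\rho$ contributes to $\int_\Omega\mathcal K(x,y)\,dy$ an amount $\asymp\log(1/\rho)$, up to $O(1)$. The region $|y-A|<2\rho$ contributes $O(1)$. This is immediate if $x_2\gtrsim\rho$. Otherwise $1_\Omega$ is constant on a half-disc of radius $c\rho$ about $(x_1,0)$, and $\mathcal K$ integrates to zero on it.

Thus $\partial_1\Phi\asymp\lambda(\rho)$ and $|X'|\lesssim(\kappa+x_2)/\lambda(x_2)\to0$. The claims follow from $U=(\Phi+x_2\partial_2\Phi,-x_2\partial_1\Phi)$. ∎

The core $\zeta$ is smooth. As $\kappa\to0$, both $\zeta$ and $U$ converge smoothly on $D$ to their values at $\kappa=0$. A neighbourhood of $\operatorname{supp}\nabla\zeta$ is foliated by nearly circular periodic orbits of $U$.

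In $\mathcal C$ we write $\lambda=\lambda(d)$. Parametrize $\Gamma$ by $\Gamma'(s)=U(\Gamma(s))$, with $\xi=0$ at $s=0$. It runs from $B$ to $A$, and $d\xi/ds\asymp\lambda$. Functions of $s$ are also regarded as functions of $\xi$, and hence of $x$.

Let $x,y\in\mathcal C$ satisfy $|x-\hat x|\le\delta d(x)$ and $|y-\hat y|\le\delta'd(y)$. Put $z=\xi(x)-\xi(y)$ and $k(z)=|z|^{-1/2}e^{-3|z|/4}$. Then
$$\begin{gathered}G(x,y)\lesssim k(z),\qquad|G(x,y)-G(\hat x,\hat y)|\lesssim(\delta+\delta')^{1/2}k(z),\\ d(y)|\nabla_yG|\lesssim e^{-|z|}\ \ (|z|\ge1),\qquad U(x)\cdot\nabla s=1+O(\delta^{1/2}).\end{gathered}\tag{2.6}$$
The kernel bounds follow from (2.2); for $|z|\le1$, use $|x-y|\gtrsim d|z|$ and $\log(1+v)\le\sqrt v$. The last statement is the interior $C^{1,1/2}$ estimate for $\Psi_*$ at scale $d$. Convolution with $k$ preserves, up to a constant, every weight whose logarithm is $5/8$-Lipschitz in $\xi$.

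## 3. The shedding mode

Let $(\zeta^\sharp,V^\sharp)$ be the core from Lemma 2.1 with $\sigma=0$ and $b=b^\sharp<1$. Put
$$\gamma=(V^\sharp-V)/R,\qquad m(t)=e^{-\gamma t},\qquad h_0=e^{x_1/R}\sin(x_2/R).$$
We make $\gamma>0$ small by taking $b^\sharp$ close to $1$. By (2.1), this second core, placed far ahead, produces to leading order a positive multiple of $mh_0$.

Let $X_\tau$ be the flow of $U$, and put
$$\mathcal R\psi=\int_0^\infty e^{-\gamma\tau}(\nabla^\perp\psi\cdot\nabla\zeta)\circ X_\tau\,d\tau.$$
Then $v=\mathcal R\psi$ solves $-\gamma v+U\cdot\nabla v+\nabla^\perp\psi\cdot\nabla\zeta=0$.

**Lemma 3.1.** *The operator $I-\mathcal RG$ is invertible on $C(\bar D)$. If $v=\mathcal R(Gv+h_0)$, then*
$$M:=\int_{\mathbb R}e^{-\gamma s}(Gv+h_0)(\Gamma(s))\,ds>0.$$
*The norm of the inverse, $M$ and $1/M$ are bounded uniformly in small $\kappa$.*

*Proof.* The operator $\mathcal RG$ is compact. It and $M$ are continuous at $\kappa=0$, the latter by dominated convergence in $\xi$. So we take $\kappa=0$ and let $\varepsilon\to0$.

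Suppose $v=\mathcal R\psi$ with $\psi=Gv+\chi h_0$ and $\chi\in\{0,1\}$. Integration by parts in $\tau$ gives, near the core,
$$v=\varepsilon^{-2}F'(\Psi_*-\Psi_*(e_2))\Big(\psi-\gamma\int_0^\infty e^{-\gamma\tau}\psi\circ X_\tau\,d\tau\Big).$$
The periods are $O(\varepsilon^2)$, so after rescaling the last average tends to the circular mean.

Put $\hat v(X)=\varepsilon^2v(e_2+\varepsilon X)$ and $\mathbf m=\int(x-e_2)v$. We claim that $\|\hat v\|_\infty\le C_\gamma(\chi+|\mathbf m|/\varepsilon)$. Otherwise, by compactness of $G_0$, a normalized subsequence converges uniformly to some $\hat v\ne0$ with zero first moment and
$$\hat v=F'(\bar\psi)(G_0\hat v-\text{its circular mean}).$$
By the discussion of (2.5), $\hat v=e\cdot\nabla\bar\zeta$ for some vector $e$. Its first moment is $-e$, a contradiction.

Since $\int v=0$, the claim gives $\int\varphi v=\mathbf m\cdot\nabla\varphi(e_2)+o(\chi+|\mathbf m|)$ for smooth $\varphi$. The equation for $v$ gives $-\gamma\mathbf m=\int(Uv+\zeta\nabla^\perp\psi)$. The terms involving $G_0$ cancel by antisymmetry, leaving
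$$-\gamma\mathbf m=V'(1)\mathbf m_2e_1+\chi\nabla^\perp h_0(e_2)+o(\chi+|\mathbf m|).$$
For $\chi=0$ this forces $\mathbf m=0$ and $v=0$, which proves invertibility.

For $\chi=1$, in the limit we have $\mathbf m_2=\partial_1h_0(e_2)/\gamma>0$ and $Gv=\mathbf m\cdot\nabla_yG(\cdot,e_2)$. On $\Gamma$ we have $\partial_{y_1}G(\cdot,e_2)=dx_2/ds$. Integrating this term by parts and using the equation for $\mathbf m_1$, we obtain
$$\lim_{\varepsilon\to0}M=\frac{\partial_1h_0(e_2)}\gamma\int e^{-\gamma s}\,\partial_b\Psi^b|_{b=1}\,ds+O(1).$$
As $\gamma\to0$, the integral tends to the positive derivative in (2.4). ∎

Define $\mathcal Sg(x)=\int G(x,\Gamma(s))g(s)\,ds$. Let $n=e^{\xi/2}$ for $s\le0$ and $n=e^{\gamma s}$ for $s\ge0$. Then $\log n$ is $1/2$-Lipschitz in $\xi$. In the next lemma, $C_*$ may depend on $\gamma$ and $\varepsilon$, but not on $\kappa$.

**Lemma 3.2.** *Let $c_\sharp=1/(\gamma M)$. There are a smooth $v_1$ and $q\in C^1(\mathbb R)$ such that, with $h_1=Gv_1+c_\sharp h_0$,*
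$$v_1=\mathcal R\Big(h_1-\frac\kappa\gamma\mathcal Sq'\Big),\qquad q'-\gamma q=-\gamma h_1+\kappa\mathcal Sq'\quad\text{on }\Gamma.\tag{3.1}$$
*Moreover $|q|+|q'|\le C_*n$, and $-\frac54\le q/n\le-\frac34$ for large $s$.*

*Proof.* Replace $q'$ by a given function $g$ on both right-hand sides. Solve the first equation by Lemma 3.1, and solve the second by integration from $s=-\infty$. This gives $q=q_0+\mathcal Tg$, with $\mathcal T$ linear. By the choice of $c_\sharp$,
$$|q_0+n1_{s>0}|\le C_*d,\qquad|q_0'|\le\gamma n+C_*d.$$

Suppose $|g|\le n$. Then $|\mathcal Sg|\le Cn/\lambda$ on $\Gamma$, and $g$ changes $h_1$ there by at most $C_*\kappa d$. Since
$$\kappa\int_0^\infty\frac{ds}\lambda\lesssim\int_0^\infty\frac{\kappa\,d\xi}{(1+\kappa\xi)^2}=1,$$
we get $|\mathcal Tg|\le(C+C_*\kappa)n$ and $|(\mathcal Tg)'|\le(C\gamma+C_*\kappa)n$. If instead $|g|\le d$, then $|\mathcal Sg|\le Cd^{1/2}$, and both bounds improve to $C_*\kappa n$.

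By contraction, the equation $g=q_0'+(\mathcal Tg)'$ has a solution with $|g-q_0'|\le(C\gamma^2+C_*\kappa)n$. For this solution, $|\mathcal Tg|\le(C\gamma+C_*\kappa)n\le n/8$. ∎

The edge of the patch will follow the curve on which the stream function equals $mq$. The negative sign of $q$ sends this curve behind $A$.

## 4. Cauchy integrals of thin layers

Let $g$ be Lipschitz on $\mathbb R$, put $z(\tau,\nu)=\tau+i(g(\tau)+\nu)$, and let $1<p<\infty$. We use the Coifman–McIntosh–Meyer theorem [CMM] in its standard maximal form: the operator
$$\varphi\mapsto\sup_{\nu\ne0}\Big|\int\frac{\varphi(\tau')\,d\tau'}{z(\tau',0)-z(\tau,\nu)}\Big|$$
is bounded on $L^p(\mathbb R)$. In this section, constants depend only on $p$ and $\|g'\|_\infty$.

**Lemma 4.1.** *Let $j(\tau,\nu)$ have compact support and satisfy $|j|\le1$. Put $\alpha(\tau)=\int|j|\,d\nu$. There is a function $\mathcal M$ with $\|\mathcal M\|_p\lesssim\|\alpha\|_p$ such that*
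$$\Big|\iint\frac{j(\tau',\nu')\,d\tau'd\nu'}{z(\tau,\nu)-z(\tau',\nu')}\Big|\lesssim\mathcal M(\tau)+|\nu|.$$

*Proof.* By symmetry assume $\nu\ge0$. Let $\mathcal F$ be the same integral with $z(\tau',\nu')$ replaced by $z(\tau',-|\nu'|)$. It is continuous, holomorphic above the graph, and $O(1/z)$ at infinity. By duality and the quoted theorem, its trace has $L^p$ norm $\lesssim\|\alpha\|_p$. Cauchy's formula and the same theorem then bound $\sup_{\nu\ge0}|\mathcal F|$ in $L^p$.

The difference of the two kernels is $O(|z(\tau,\nu)-z(\tau',\nu')|^{-1})$. So the region $|\tau-\tau'|+|\nu'|\le3\nu$ contributes $O(\nu)$. Elsewhere the difference is bounded by a multiple of the Poisson kernel $|\nu'|/(|\tau-\tau'|^2+\nu'^2)$. The integral of this kernel against $|j|$ has $L^p(d\tau)$ norm $\lesssim\|\alpha\|_p$, by duality and the Hardy–Littlewood maximal theorem. ∎

## 5. Shedding for all time

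Fix geometric constants $\beta<1/(8R)$ small and $K$ large, and put $p=80/\beta$. These are chosen before $\gamma$. The exponent $a\in[\beta/8,\beta/4]$ is chosen in Section 6.

From now on, constants in $\lesssim$ and $O(\cdot)$ may depend on $\gamma,\varepsilon,a,L$, but **not on $\eta,\kappa,T$**. The symbol $o(1)$ denotes a quantity tending to zero as $T\to\infty$, uniformly for $t\ge T$.

### Scales

Put $Q(\xi)=\lambda d^2$. Define $\xi_A(t)>0$ by $Q(\xi_A)=Lmn(\xi_A)$, and set
$$\mu=mn(\xi_A),\qquad w=L^{-1}\mu e^{a(\xi-\xi_A)},\qquad W=w^{1-1/p}Q^{1/p},\qquad N=mn+W.$$
Define $\xi_B(t)<0$ by $Q(\xi_B)=LW(\xi_B)$. Put $r=d(\xi_A)$, $r_B=d(\xi_B)$ and $w_0(t)=w(t,0)$.

In terms of the stream function, $N$ will bound the displacement of the edge of the patch. Its deviation from the mode of Lemma 3.2 will be bounded by $w$ in an $L^p$ sense, and by $W$ pointwise.

Implicit differentiation gives, as $t\to\infty$,
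$$\xi_A'\to\frac\gamma2,\qquad\frac{\mu'}\mu\to-\gamma,\qquad\xi_B'\to-\frac{\gamma(2+a)}{4-2a},\qquad\frac{w_0'}{w_0}\to-\Big(1+\frac a2\Big)\gamma.\tag{5.1}$$
In particular,
$$\lambda(r)\ge\kappa\gamma t/3,\qquad m^{3/4}\le r_B\le m^{1/2},\qquad m^{1+2a}=o(w(\xi_B)).$$

On $[\xi_B,\xi_A]$ we have $a/2\le\partial_\xi\log W\le1/2$ and $w\le W\le\mu/4$. Also $mn(\xi_B)=o(W(\xi_B))$. Write $r_*=r$ on the side of $A$ and $r_*=r_B$ on the side of $B$. Comparison with the endpoints gives
$$\delta:=N/Q\le4L^{-1}(r_*/d)^{7/5}.\tag{5.2}$$

Errors will be measured by
$$\mathfrak e=\mu e^{-2a(\xi_A-\xi)}+w(\xi_B)=w\big(Le^{-a(\xi_A-\xi)}+e^{-a(\xi-\xi_B)}\big).$$
On $[\xi_B,\xi_A]$,
$$\mathfrak e\lesssim w,\qquad\|\mathfrak e/w\|_{L^p(d\xi)}\lesssim1,\qquad\mathfrak e=o(\lambda w),\qquad mn(r_*/d)^{1/2}\lesssim\mathfrak e.\tag{5.3}$$
The third bound holds because $\lambda\to\infty$ at both endpoints. For the last, the left side is at most $\mu(r/d)^{1/2}$ if $\xi\ge0$, and it is $O(m^{5/4})$ if $\xi\le0$.

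### The forward problem

Call a function $h(t,x)$, $t\ge T$, *admissible* if:

* it vanishes on $\partial S$ and is Lipschitz in $t$;
* $\nabla h$ is bounded, continuous, and Lipschitz in $x$;
* on $\{x_1<7,\ |x-e_2|>1/4\}$ it is harmonic and
$$|h-mh_1|+|\partial_t(h-mh_1)|\le\eta w_0.\tag{5.4}$$

Time derivatives are understood almost everywhere. On $\{x_1\le6\}\setminus D$, harmonicity improves the right side of (5.4) to $O(\eta w_0x_2)$. It also gives $|\nabla h|\lesssim m$ and $|\partial_1h|\lesssim mx_2$ there.

Consider
$$D_t\theta:=\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp\Psi,\qquad\Psi=\Psi_*+h+\kappa G(\theta-1_\Omega).\tag{5.5}$$
This is the Euler equation for $\kappa\theta$ with an added Lipschitz drift. By Yudovich theory it is globally well posed, and the solution depends continuously on the drift on bounded time intervals.

Put $c_1=c/L$ and $\ell(t)=\exp(-c\kappa\gamma t^2)$, with $c$ small and geometric.

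**Proposition 5.1.** *There is $\theta(T)\in C_c^\infty(S)$ with values in $[0,1]$ such that, for every admissible $h$ and all $t\ge T$:*

1. *$\theta=1$ on $D$ and $\theta=0$ for $x_1\ge3$;*
2. *$|G(\theta-1_\Omega)+\gamma^{-1}m\mathcal Sq'|\lesssim w_0$ on $D$;*
3. *$\theta(t,x_1,2\ell)=1$ for $|x_1-A|\le c_1r/2$.*

We prove this by confining all transitions of $\theta$ to a moving set $Z$. Put $\mathcal C_t=\mathcal C\cap\{\xi_B\le\xi\le\xi_A\}$ and $f=\Psi-mq$. Let $Z=Z_0\cup Z_B\cup\Sigma\cup Z_-$, where
$$\begin{aligned}Z_0&=\{A-c_1r\le x_1\le B-c_1r_B,\ x_2\le\max(H_1,H_2,H_3)\},\\ Z_B&=\{|x_1-B|\le c_1r_B,\ \xi\le\xi_B\},\\ \Sigma&=\{x\in\mathcal C_t:|f|\le W\},\\ Z_-&=\{x_1\le A-c_1r,\ x_2\le H_-\}.\end{aligned}$$
The heights are
$$H_1=\ell,\qquad H_2=r\Big(\frac{A-x_1}{c_1r}-\frac12\Big)_+^2,\qquad H_3=(c_1r_B)^{1+K}\frac{(x_1-A-r)_+^2}{(B-x_1)^K},$$
$$H_-=2r^{1+\beta}(A-x_1)^{-\beta}e^{\beta(A-x_1)}.$$
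We write $H$ for the height of $Z_0$ or $Z_-$.

Fluid in the layer $Z_0$ either passes directly into the tail $Z_-$, or reaches it through the box $Z_B$ and the strip $\Sigma$.

Choose $C_1$ with $|h|\le C_1mn/2$ on $\mathcal C$, and put $L_0=C_1+2+\sup(|q|+|q'|/\gamma)/n$. Both can be bounded independently of $L$ and $\kappa$, and we take $L\gg L_0$. Let $\mathcal B_A,\mathcal B_B$ be the half-discs about $A,B$ of radii $Lr,Lr_B$. Set
$$\Sigma_*=\{x\in\mathcal C_t:|\Psi_*|\le L_0N\},\qquad Y'=\mathcal B_A\cup\mathcal B_B\cup Z_0\cup Z_-,\qquad Y=\Sigma_*\cup Y'.$$

### Step 1. Fields generated in $Y$

Assume that $\sigma=\theta-1_\Omega$ is supported in $Y$. We prove four estimates.

**(a)** *We have $|\nabla G\sigma|\lesssim1$ everywhere. For $|x|\le6$ the bound improves to $O(r)$, and to $O(r_B)$ if also $x_1\ge1$.*

The first bound follows from (2.2). A unit $\xi$-interval of $\Sigma_*$ has length $O(d)$ and width $O(\delta d)$. It contributes $O(d\delta^{3/4})=O(r_*(r_*/d)^{1/20})$, and these terms sum to $O(r_*)$. The half-discs contribute $O(r_*)$. By (2.2), a layer on the axis contributes at most a multiple of its height; the growth of $H_-$ is absorbed by the exponential factor. Finally, for $x_1\ge1$ the part of $Y$ in $y_1\le0$ contributes only $m^{1-o(1)}\ll r_B$.

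**(b)** *We have $|\partial_1G\sigma|\lesssim H$ on $Z_-\cup(Z_0\setminus2\mathcal B_A)$.*

By (2.2),
$$|\partial_1G\sigma(x)|\lesssim H\Big(1+\int_{Y\cap\{H<|x-y|<1\}}\frac{y_2\,dy}{|x-y|^3}\Big).$$
Within distance $c\rho(x)$ of $x$, the set $Y$ has height $O(H)$, so this region contributes $O(1)$ to the integral. Farther away, use dyadic annuli about the nearer of $A,B$. The set $Y$ fills a fraction $O(r_*/\rho')$ of the annulus of radius $\rho'$, so the sum is $O(1)$.

**(c)** *For $x\in\mathcal C_t$ we have $\int_{Y'}(G+|\nabla_yG\cdot u|)\,dy\lesssim\mathfrak e$.*

On $2\mathcal B_A$ we have $|u|\lesssim\lambda(r)r$, which gives a contribution $O(\mu e^{-(\xi_A-\xi)})$. Similarly, $2\mathcal B_B$ gives $O(Q(\xi_B))=O(w(\xi_B))$.

For the remaining $y\in Y'$, estimates (a) and (b) give $|u_1|\lesssim\lambda(\rho)|x-y|$ and $|u_2|\lesssim\lambda(\rho)H$, with $\rho=\rho(y)$. By (2.2), these points contribute at most a multiple of
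$$\int\frac{x_2\,e^{-|x_1-y_1|/2R}}{|x-(y_1,0)|^2}\,\lambda(\rho)H^2\,dy_1.$$
On this part of $Z_0$ we have $\lambda H^2\lesssim w(\xi_B)$. On this part of $Z_-$ we have $\lambda H^2\lesssim\mu(r/z)^{2\beta}e^{2\beta z}$, where $z=A-y_1$. The latter contributes $O(\mu(r/|x-A|)^{2\beta})=O(\mathfrak e)$, since $\beta\ge4a$.

**(d)** *We have $|G\sigma|\lesssim N$ on $\mathcal C_t$.*

By (2.6), the set $\Sigma_*$ contributes $O(k*N)=O(N)$. For $Y'$, use (c).

### Step 2. The bootstrap

The first hypothesis is
$$|\Psi-\Psi_*|\le C_1N,\qquad|u-U|\le c\lambda d\qquad\text{on }\mathcal C_t,\tag{H1}$$
with $c$ so small that $u\cdot\nabla\xi\asymp\lambda$. Then $-\partial_{|x|}f\asymp\lambda d$ and $|\nabla f|\lesssim\lambda d$. The area element is $df\,d\xi/(u\cdot\nabla\xi)$. By (5.2), the strip $\Sigma\subset\Sigma_*$ stays away from the sides of the collar, and $\{f=0\}$ is a uniformly Lipschitz polar graph.

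Let $P(t)$ be the region bounded by this graph, the vertical segments below its endpoints, and the axis. Put
$$j=\theta-1_P,\qquad\Sigma'=\Sigma\setminus\{\xi>0,\ d<\sqrt L\,r\}.$$
The set $\Sigma'$ meets the other three pieces of $Z$ only at $\xi=\xi_B$, and $\Sigma\setminus\Sigma'\subset\mathcal B_A$. The remaining hypotheses are
$$j=0\quad\text{outside }Z,\tag{H2}$$
$$E:=\int_{\Sigma'}|j|\,|f|^{p-1}w^{-p}\,dx\le E_0.\tag{H3}$$
The constant $E_0\lesssim1$ is fixed in Step 4.

In Steps 2–5 we assume (H1)–(H3). Then $\theta-1_\Omega$ is supported in $Y$. Since $\kappa$ is small, (a) and (d) show that (H1) holds strictly.

We next check that the pieces of $Z$ fit together.

* At $\xi=\xi_A$, points of $\Sigma$ have $\Psi\in[-\frac32\mu,-\frac12\mu]$ and $|\Psi-\Psi_*|\le(O(\kappa)+o(1))\mu$. Since $\Gamma$ is vertical at $A$, they satisfy $A-x_1\asymp\mu/(\lambda(r)r)=r/L$ and $x_2<2r$. So they lie in the interior of $Z_-$, with $x_1\le A-2c_1r$.
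* At $\xi=\xi_B$ we have $|f-\Psi_*|\le(O(\kappa)+o(1))W$. On the top of $Z_B$ we have $|\Psi_*|\le Cc_1Q\le W/4$. So this top lies in $\{|f|<W\}$, and the curve $f=0$ starts in its middle half.
* The left and right ends of $Z_0$ lie in $Z_-$ and $Z_B$, strictly below their tops.

In particular, $\partial P\subset Z$.

### Step 3. The equation for $f$

By (5.5) and the divergence theorem, with $\partial P$ oriented counterclockwise,
$$\partial_tG\theta(x)=\int\nabla_yG\cdot u\,\theta\,dy=\oint_{\partial P}G\,d\Psi+\int_Z\nabla_yG\cdot u\,j\,dy.$$
Let $x\in\Sigma$. On the curve $f=0$ we have $d\Psi=mq'\,ds$. By (2.6), (5.2) and (5.3), moving both $x$ and this curve radially onto $\Gamma$ costs $O(\mathfrak e)$. Extending the integral to all of $\Gamma$ costs $O(\mu e^{-3(\xi_A-\xi)/4}+mr_B^{1/2})=O(\mathfrak e)$.

The vertical segments contribute $O(\mathfrak e)$, like the half-discs in (c). The axis contributes nothing, and (c) covers $Z\setminus\Sigma'$. Therefore
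$$\partial_tG\theta(x)=m\mathcal Sq'(\hat x)+J(x)+O(\mathfrak e),\qquad J(x):=\int_{\Sigma'}\nabla_yG\cdot u\,j\,dy.\tag{5.6}$$
The same argument applies to $x\in D$, with $\hat x$ replaced by $x$ and $\xi$ by $0$.

On $\Sigma$, (2.6), (a), (5.3) and (5.4) also give
$$m\,u\cdot\nabla q=mq'+O(\mathfrak e),\qquad\partial_th=-\gamma mh_1(\hat x)+O(\mathfrak e+\eta w_0d).$$
Since $u\cdot\nabla\Psi=0$, we have $D_tf=\partial_t\Psi+\gamma mq-m\,u\cdot\nabla q$. The main terms cancel by (3.1), leaving
$$D_tf=\kappa J+O(\mathfrak e+\eta w_0d)\qquad\text{on }\Sigma.\tag{5.7}$$
On the other hand, since $\gamma\ll a$,
$$D_t\log w\ge c\lambda,\qquad D_t\log W\ge c\lambda.\tag{5.8}$$

### Step 4. The moment estimate

Integrating over the radial sections of $\Sigma'$, put
$$\alpha(\xi)=\int|j|\,df,\qquad I(\xi)=\int|j||f|^{p-1}df,\qquad\mathcal D=\int Iw^{-p}\,d\xi.$$
Since $|j|\le1$, we have $\alpha^p\lesssim I$. Hölder's inequality then gives $\int|j||f|^{p-2}df\lesssim I^{1-1/p}$. Also $E\lesssim\mathcal D$.

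We claim that on $\Sigma$,
$$|J|\lesssim|f|+\mathcal M(\xi),\qquad\|\mathcal M/w\|_p\lesssim\|\alpha/w\|_p\lesssim\mathcal D^{1/p}.\tag{5.9}$$
Let $\xi(x)\in[l,l+1]$ with $l\in\mathbb Z$. By (2.6), sources outside $[l-1,l+2]$ contribute $O(e^{-|\cdot|}*\alpha)$. For the other sources, $\nabla_yG$ is the Cauchy kernel, up to a constant factor and complex conjugation, plus $O(1/d)$. This error contributes $O(\int_{l-1}^{l+2}\alpha)$.

For the Cauchy kernel, use the conformal coordinate $\log(x_1+ix_2)$, which changes the kernel by a bounded factor depending on the source and a bounded error. In this coordinate $\{f=0\}$ is a Lipschitz graph over $\vartheta$, and $|\nu|\asymp|f|/(\lambda d)$. Apply Lemma 4.1 to the bounded density $uj/(\lambda d)$, and sum the $p$-th powers over $l$ with the weight $w^{-p}$. This proves (5.9).

On $\Sigma'$ we have
$$|j||f|^{p-1}=\theta f_-^{p-1}+(1-\theta)f_+^{p-1},$$
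and $\theta$ is transported. By (H2), this density vanishes on the sides of $\Sigma'$. The flux of $E$ entering at $\xi_B$ is $O((W/w)^p(\xi_B))=O(1)$, and the flux at the other end is outward. Hence (5.3) and (5.7)–(5.9) give
$$E'\le-c\mathcal D+O(\kappa\mathcal D)+O(\mathcal D^{1-1/p})+O(1).$$
These constants do not depend on $E_0$. So we may fix $E_0\lesssim1$ such that $E'<0$ whenever $E\ge E_0/2$. By Step 6 we may also assume $E(T)\le E_0/2$. Then (H3) holds strictly.

We also need a pointwise bound. By (H3), the $L^p$ norm of $\alpha$ on a unit $\xi$-interval is $O(\lambda^{1/p}w)$. In $J(x)$, sources with $|\xi-\xi'|\le W/Q$ lie within distance $O(dW/Q)$ of $x$, and contribute $O(W)$. By Hölder's inequality, the remaining sources contribute $O(\lambda^{1/p}w(Q/W)^{1/p})$. Since $w(Q/W)^{1/p}\le W$,
$$|J|\lesssim\lambda^{1/p}W\ \text{ on }\Sigma.\tag{5.10}$$
On $D$ there is no singularity, and $|J|\lesssim w_0$.

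### Step 5. Trajectories cannot leave $Z$

By Step 2, the ends of $Z_0$, the top of $Z_B$ and the end $\xi=\xi_A$ of $\Sigma$ lead into other pieces. We show that the flow crosses every other face strictly inward, relative to the motion of that face.

*The strip $\Sigma$.* On $|f|=W$, estimates (5.3), (5.7), (5.8) and (5.10) give
$$|D_tf|\le(O(\kappa+\eta)+o(1))\lambda W<D_tW.$$
At the inlet, $D_t(\xi-\xi_B)>0$.

*Vertical faces.* On $(Z\setminus\Sigma)\cap\{|x_1|\le4\}$, Proposition 2.2 and (a) give
$$u_1=\Lambda\,(B^2-x_1^2)+O(r),\tag{5.11}$$
and the error is $O(r_B)$ when $x_1\ge1$. Since $\lambda(r_*)\to\infty$, the first term dominates wherever $|x_1-A|\ge c_1r/2$ and $|x_1-B|\ge c_1r_B$. It also dominates the speed $O(r_*)$ of the faces. So the flow enters through the sides of $Z_B$ and through the right side of $Z_-$.

*The top of $Z_-$.* With $z=A-x_1$, we have
$$D_t\log H_-\ge-\gamma+\beta|u_1|(1-1/z),$$
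while $u_2/x_2=U_2/x_2+O(\kappa)+o(1)$ by (b). For $z\le2$, these quantities are respectively at least $-\gamma-C\beta\lambda(\rho)$ and at most $-c\lambda(\rho)$. For $z\ge2$, they are at least $c\beta-\gamma$ and at most $O(\kappa)+o(1)$. In both cases $D_t\log H_->D_t\log x_2$. Where $H_->\pi R$ there is nothing to check.

*The top of $Z_0$ near $A$.* We claim that on this face, within $2\mathcal B_A$,
$$u_2/x_2\le-c\lambda(r).\tag{5.12}$$
Let $x^*=(A,r)$. By Proposition 2.2 it suffices to show that
$$\int\mathcal K(x,y)\theta\,dy=\int_\Omega\mathcal K(x^*,y)\,dy+O(1).$$
Outside $10\mathcal B_A$, the kernels differ by $O(r|y-A|^{-3})$, and $\theta-1_\Omega$ contributes $O(1)$ as in (b). Inside $10\mathcal B_A$, the integral for $x^*$ is $O(1)$. So is the integral for $x$, if $x_2\ge c_1r/100$.

Suppose instead that $x_2<c_1r/100$. Since $H_2\le x_2$, we have $x_1\ge A-0.6c_1r$. The half-disc of radius $c_1r/4$ about $(x_1,0)$ then lies in $P$ and meets $Z$ only in $Z_0$. The rest of $10\mathcal B_A$ contributes $O(1)$. On the half-disc, $\mathcal K$ has integral zero, and $1-\theta$ is supported in
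$$y_2\le H(y_1)\lesssim x_2+|y_1-x_1|^2/r.$$
The integral of $|\mathcal K|$ over this set is
$$O\Big(1+\int_{x_2}^r(x_2+z^2/r)^2z^{-3}dz\Big)=O(1).$$
This proves (5.12).

*The three graphs forming the top of $Z_0$.*

* If $H=H_1$, then $x_1\le A+2r$, because $\ell$ decays superexponentially. By (5.12) and $\lambda(r)\ge\kappa\gamma t/3$, we have $u_2/x_2<\ell'/\ell$.
* If $H=H_2$, then $u_1<0$ by (5.11). So $D_t\log H_2\ge r'/r\ge-\gamma$, and (5.12) applies again.
* If $H=H_3$, then $u_1>0$ and $D_t\log H_3\ge-(1+K)\gamma+Ku_1/(B-x_1)$. For $x_1\le-1$, we have $u_2/x_2\le-c$ by (5.12) or (b), which suffices because $K\gamma\ll1$. For $x_1\ge-1$, we have $u_2/x_2\le C\lambda(\rho)$ and $u_1/(B-x_1)\ge c\lambda(\rho)$, which suffices because $K$ is large.

All these faces are compact, and all the inequalities and inclusions are strict. Every term is continuous in time except $\partial_t(h-mh_1)$, for which we used only the standing bound (5.4). So if (H1)–(H3) hold up to some time, then $Z$ is forward invariant slightly longer, and (H1) and (H3) persist.

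A trajectory outside $Z$ has then been outside $Z$ at all earlier times, so it has never crossed $\partial P$. Thus (H2) persists too. The hypotheses are closed conditions, so they hold for all time once they hold at time $T$.

### Step 6. Initial data and conclusion

Let $P_T$ be the region bounded by the curve $\{\Psi_*=mq'/\gamma\}\cap\mathcal C_T$, the vertical segments below its endpoints, and the axis. Choose $\theta(T)\in C_c^\infty(P_T)$ with values in $[0,1]$, equal to $1$ outside a sufficiently thin neighbourhood of $\partial P_T$. This choice does not depend on $h$.

The function $\theta(T)-1_\Omega$ is supported in $Y$, so Step 1 gives (H1). On $\Sigma_*$ the area element is $(1+O(\delta^{1/2}))\,d\Psi_*\,ds$. As in Step 3, on and near the curve,
$$G(\theta(T)-1_\Omega)=-\gamma^{-1}m\mathcal Sq'(\hat x)+O(\mathfrak e).$$
Also $h=mh_1(\hat x)+o(\mathfrak e)+O(\eta w_0d)$ there, since $m\delta d\lesssim mr$. The main terms in $f$ add up to
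$$\gamma^{-1}m(q'+\gamma h_1-\kappa\mathcal Sq'-\gamma q)=0.$$
Hence $|f|\le(O(\kappa)+o(1))\mathfrak e+O(\eta w_0d)\le W/2$ there. The vertical segments lie in $Z_-$ and $Z_B$, as in Step 2. This gives (H2), and (5.3) gives $E(T)\lesssim1$.

So (H1)–(H3) hold for all $t\ge T$. Assertions 1 and 3 follow from (H2). On $D$, equation (5.6) gives $\partial_tG\theta=m\mathcal Sq'+O(w_0)$, and $G(\theta-1_\Omega)\to0$ there. Integrating from $t=\infty$ proves assertion 2. ∎

## 6. The cores and the proof of the theorem

We describe the first core. The same statements hold for $\zeta^\sharp$ in its own frame.

Let $z$ be a small, exponentially decaying velocity perturbation. Let $X^z(\tau;t,x)$ be the flow of $U+z$, and put
$$\mathcal W(z)(t,x)=\int_t^\infty(z\cdot\nabla\zeta)(\tau,X^z(\tau;t,x))\,d\tau.$$
Then $\zeta+\mathcal W(z)$ is transported by $U+z$. Define the linear operator $\mathcal W_0$ by the same formula, with the flow of $U$ in place of $X^z$. In particular $\mathcal W_0(m\nabla^\perp\psi)=m\mathcal R\psi$.

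Fix a closed annulus $\mathcal A$ of periodic orbits whose interior contains $\operatorname{supp}\nabla\zeta$. For large $T$, trajectories meeting $\operatorname{supp}\nabla\zeta$ stay in a compact subset of this interior, because $z$ is small and integrable in time. So we may cut off $z$ inside $\mathcal A$.

Write $\|v(t)\|=\|v(t)\|_{W^{1,\infty}}+\|\partial_tv(t)\|_\infty$. For a weight $\varpi$, let $\mathcal X_\varpi$ be the space of Lipschitz functions of $(t,x)$, $t\ge T$, supported within $2\varepsilon$ of the centre of the core, with norm $\operatorname{ess\,sup}_t\|v(t)\|/\varpi(t)$.

**Lemma 6.1.**

*(i) Let $k\ge1$ and $\gamma'>0$. If $\|z(t)\|_{C^{k,1/2}}=O(e^{-\gamma't})$, then the same bound holds for $\mathcal W(z)$, and*
$$\|\mathcal W(z)(t)-\mathcal W_0(z)(t)\|=O(e^{-4\gamma't/3}).$$

*(ii) For all but countably many $\gamma'>0$, the following holds. If $\varpi'/\varpi$ is uniformly close to $-\gamma'$ and $\kappa$ is small, then $I-\mathcal W_0\nabla^\perp G$ has a right inverse on $\mathcal X_\varpi$. This right inverse is bounded independently of $\kappa,T,\varpi$, and it is continuous on bounded sets for locally uniform convergence.*

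*Proof.* (i) In action-angle coordinates on $\mathcal A$, all derivatives of $X_\tau$ grow polynomially. The map $X_{t-\tau}\circ X^z(\tau;t,\cdot)$ is therefore the flow of a field with $C^{k,1/2}$ norm $O((1+\tau-t)^{C_k}e^{-\gamma'\tau})$. So it is bounded in $C^{k,1/2}$ and lies within $O(e^{-\gamma't})$ of the identity.

It follows that $\mathcal W(z)$ and $\mathcal W_0(z)$ are $O(e^{-\gamma't})$ in $C^{k,1/2}$, and differ by $O(e^{-2\gamma't})$ in $C^0$. Interpolation gives the $C^1$ bound on the difference. Its time derivative is controlled by
$$(\partial_t+U\cdot\nabla)(\mathcal W(z)-\mathcal W_0(z))=-z\cdot\nabla\mathcal W(z).$$

(ii) First let $\kappa=0$. On $C^1$ functions supported in $\mathcal A$, the operator
$$\mathcal Lv=-U\cdot\nabla v-\nabla^\perp Gv\cdot\nabla\zeta$$
generates a group. This group is a compact perturbation of the transport group, which grows polynomially in both time directions. Hence the spectrum of $e^{\mathcal L}$ in the open unit disc consists of isolated eigenvalues.

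Suppose that none has modulus $e^{-\gamma'}$. Let $\Pi_-$ be the spectral projection for the smaller moduli, and let $\Pi_+=I-\Pi_-$. For some $\iota>0$ and all $\tau\ge0$,
$$\|e^{\tau\mathcal L}\Pi_-\|\lesssim e^{-(\gamma'+2\iota)\tau},\qquad\|e^{-\tau\mathcal L}\Pi_+\|\lesssim e^{(\gamma'-2\iota)\tau}.$$
Given $g\in\mathcal X_\varpi$, put $\tilde g=-\nabla^\perp Gg\cdot\nabla\zeta$ and
$$\tilde v(t)=\int_T^te^{(t-\tau)\mathcal L}\Pi_-\tilde g\,d\tau-\int_t^\infty e^{(t-\tau)\mathcal L}\Pi_+\tilde g\,d\tau.$$
If $|\varpi'/\varpi+\gamma'|\le\iota$, then $\|\tilde v\|_{\mathcal X_\varpi}\lesssim\|g\|_{\mathcal X_\varpi}$. Since $\tilde v$ decays and solves $\partial_t\tilde v=\mathcal L\tilde v+\tilde g$, it equals $\mathcal W_0\nabla^\perp G(g+\tilde v)$. So $g\mapsto g+\tilde v$ is a right inverse. Its continuity follows by dominated convergence.

As $\kappa\to0$, the operator $\mathcal W_0\nabla^\perp G$ converges in norm. Indeed, $U$ and $\zeta$ converge smoothly, and $\nabla^\perp G$ maps Lipschitz functions to $C^{1,1/2}$. A Neumann series gives the result for small $\kappa$. ∎

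### Proof of the theorem

Using the value of $\gamma$ at $\kappa=0$, choose $a$ so that $(1+a/2)\gamma$ is not exceptional for the first core. Choose $\gamma_2\in(3\gamma/4,\gamma)$ not exceptional for the second. By (5.1), Lemma 6.1 gives right inverses $\mathcal I$ on $\mathcal X_{w_0}$ and $\mathcal I^\sharp$ on $\mathcal X^\sharp_{e^{-\gamma_2t}}$.

Let $\eta'$ be a small multiple of $\eta$. Consider the pairs $(\varphi,v^\sharp)$ in these two spaces with norms at most $\eta'$ and $1$, respectively. They form a convex set, compact for locally uniform convergence. Put $v=mv_1+\varphi$ and
$$h=Gv+G\big[(\zeta^\sharp+v^\sharp)(\,\cdot-(R\gamma t+x_\sharp)e_1)\big].$$
By (2.1), we can fix $x_\sharp$ so that the second term equals $c_\sharp mh_0+O(m^{7/4})$ for $x_1\le7$, with the corresponding bound on its time derivative. Hence $h$ is admissible. Let $\theta$ be given by Proposition 5.1.

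The velocity perturbation acting on the first core is $z=\nabla^\perp(h+\kappa G(\theta-1_\Omega))$. By Proposition 5.1,
$$z=m\nabla^\perp\Big(h_1-\frac\kappa\gamma\mathcal Sq'\Big)+\nabla^\perp G\varphi+\nabla^\perp\psi,$$
where $\psi$ is harmonic in $D$ and $|\psi|\lesssim\kappa w_0+m^{7/4}$. By (3.1), the required equation $v=\mathcal W(z)$ therefore follows from
$$\varphi=\mathcal I\big[\mathcal W_0(\nabla^\perp\psi)+\mathcal W(z)-\mathcal W_0(z)\big].\tag{6.1}$$
Since $z=O(m)$ in $C^{1,1/2}$ and $m^{4/3}=o(w_0)$, the right side has norm $O(\kappa)+o(1)\le\eta'$.

In the frame of the second core, the perturbation is $z^\sharp=\nabla^\perp(Gv^\sharp+\psi^\sharp)$. Here $\psi^\sharp$ is generated by $\zeta+v+\kappa\theta$. It is harmonic near that core, and it is $O(m)$ by (2.1). The equation $v^\sharp=\mathcal W^\sharp(z^\sharp)$ follows from
$$v^\sharp=\mathcal I^\sharp\big[\mathcal W_0^\sharp(\nabla^\perp\psi^\sharp)+\mathcal W^\sharp(z^\sharp)-\mathcal W_0^\sharp(z^\sharp)\big].\tag{6.2}$$
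The right side has norm $o(1)$.

The right sides of (6.1) and (6.2) thus define a self-map of the compact convex set. It is continuous, by continuous dependence in (5.5) and dominated convergence. The Schauder–Tychonoff theorem gives a fixed point.

At the fixed point, each of $\zeta+v$, $\kappa\theta$ and the translate of $\zeta^\sharp+v^\sharp$ is transported by the total velocity. Their sum $\omega$ therefore solves (1.1) in the frame moving with speed $V$.

If $v$ decays exponentially in $C^{k,1/2}$, then $z$ does so in $C^{k+1,1/2}$. By Lemma 6.1(i), so does $v$. The same applies to $v^\sharp$. Hence $\omega(T)\in C_c^\infty(S)$. Its odd extension is smooth and compactly supported on the cylinder, and $\omega$ is the unique solution with this datum. By (2.1), its velocity in the fixed frame decays exponentially with all derivatives.

Near $A$ we have $\omega=\kappa\theta$. For $|x_1-A|\le c_1r/2$, the vorticity equals $0$ at $x_2=0$ and $\kappa$ at $x_2=2\ell$. Hölder's inequality gives
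$$\|\nabla\omega(t)\|_{L^s}\ge\kappa\,(c_1r)^{1/s}(2\ell)^{-(1-1/s)}\qquad(t\ge T).$$
Here $r\ge e^{-\gamma t}$ and $\ell=\exp(-c\kappa\gamma t^2)$. Taking $T$ as the initial time and rescaling space by $R$ proves the theorem. ∎
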